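\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd,amsmath}

\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\id}{id}
\newcommand{\D}{\mathbf D}
\newcommand{\B}{\mathrm B}
\newcommand{\cc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\op}{\mathrm{op}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{question}{Question}
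\theoremstyle{definition}
\newtheorem*{defs}{Definition}
\newtheorem*{conv}{Convention}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Comparison and localization for derivator $K$-theory]{The comparison and localization problems for derivator $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-theory of a triangulated derivator with a bounded $t$-structure is shown to be Quillen's $K$-theory of the heart. Hence Maltsiniotis's comparison conjecture holds for all abelian categories. For exact categories it is false, already for $K_2(\Z/4)$, and his localization conjecture is false as well. For the projective modules over a commutative noetherian $\Q$-algebra, the comparison conjecture holds if and only if the algebra is regular.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

This paper determines whether derivator $K$-theory agrees with Quillen's $K$-theory and whether it satisfies localization.

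Garkusha \cite{G} and Maltsiniotis \cite{M} attach a space $K(\D)$ to a triangulated derivator $\D$. An exact category $\cc E$ gives the derivator $\D^b(\cc E):I\mapsto D^b(\cc E^I)$ and a comparison map
$$\rho:K(\cc E)\to K(\D^b(\cc E)).$$
Maltsiniotis conjectured that $\rho$ is an equivalence, that exact sequences of triangulated derivators give fibrations in $K$-theory, and that additivity holds.

Additivity was proved by Cisinski and Neeman \cite{CN}, and for left pointed derivators by Coley \cite{Co}. The map $\rho$ is bijective on $K_0$ \cite{M} and on $K_1$ \cite{Mu}, and surjective on $K_2$ \cite{R}. In higher degrees, the best result we know is Garkusha's theorem \cite[Theorem 7.1]{G}: $\rho$ has a homotopy left inverse if $\cc E$ is abelian, or is a subcategory of an abelian category as in Quillen's Resolution Theorem. The analogue of the comparison conjecture for Waldhausen categories is false \cite{TV,MR}. Muro and Raptis \cite{MR} also showed that at least one of the comparison and localization conjectures fails, without deciding either.

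Our first result turns Garkusha's retraction into an equivalence, under a weaker hypothesis.

\begin{thmA}
Let $\D$ be a triangulated derivator whose underlying category has a bounded $t$-structure with heart $\cc A$. Then $K(\D)\simeq K(\cc A)$.

The map $\rho$ is an equivalence for every exact category $\cc E$ such that $D^b(\cc E)$ admits a bounded $t$-structure. This includes all abelian categories and all the categories of \cite[Theorem 7.1]{G}.
\end{thmA}

Theorems of the heart are due to Neeman for triangulated categories (see \cite{N}) and to Barwick \cite{Ba} for stable $\infty$-categories. Our proof uses neither result. It does borrow Barwick's idea of passing to a truncated category in which every map counts as a cofibration. The fibration theorem he uses is replaced here by explicit simplicial homotopies, which make sense in any triangulated derivator.

Without a $t$-structure even the retraction is lost.

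\begin{thmB}
The comparison and localization conjectures are both false.
\begin{enumerate}
\item For $\cc E=\proj\Z/4$ one has $K_2(\cc E)=\Z/2$ and $K_2(\D^b(\cc E))=0$.
\item For a field $k$ and $\Lambda=k[\varepsilon]/\varepsilon^2$, derivator $K$-theory does not take the exact sequence $\D^b(\proj\Lambda)\to\D^b(\fmod\Lambda)\to\D_{\stmod\Lambda}$ to a fibration.
\end{enumerate}
\end{thmB}

For commutative noetherian rings containing $\Q$, the hypothesis of Theorem~A is exactly the right one.

\begin{thmC}
Let $R$ be a commutative noetherian $\Q$-algebra. Then $\rho:K(R)\to K(\D^b(\proj R))$ is an equivalence if and only if $R$ is regular.
\end{thmC}

We prove versions of all three theorems for Raptis's $n$-derivators, for every $n\geq1$. In particular his connectivity estimate for the comparison map is optimal, as expected in \cite{R}, even for finite-dimensional algebras.

\section{Triangulated derivators}

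\subsection{Notation}
Posets are finite, $[p]=\{0<\dots<p\}$, and $e=[0]$. A sieve is a downward closed subposet, and a cosieve is the complement of a sieve. Grading is homological. An equivalence of spaces means a weak homotopy equivalence. Modules in $\proj R$ and $\fmod R$ are finitely generated.

We use two facts on simplicial spaces. Realization preserves levelwise equivalences. It also preserves levelwise homotopy fibre sequences whose base is connected in every degree \cite[Lemma 5.2]{W1}.

\subsection{The axioms used}
Let $\D$ be a small triangulated derivator \cite{M}. We think of $\D(P)$ as a category of covariant $P$-diagrams and evaluate $\D$ on posets only. Restriction $u\mapsto u^*$ is strictly functorial, and the following hold \cite{M,Gr}.
\begin{itemize}
\item[(D1)] Each $\D(P)$ is triangulated, each $u^*$ is exact, and isomorphisms are detected pointwise.
\item[(D2)] The functor $u^*$ has adjoints $u_!$ and $u_*$, computed pointwise by homotopy colimits and limits. For the inclusion of a sieve (resp.\ cosieve), $u_*$ (resp.\ $u_!$) is extension by zero.
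\item[(D3)] The functor $\D(P\times[1])\to\D(P)^{[1]}$ is full and essentially surjective.
\end{itemize}
Both $P\mapsto\D(P\times Q)$ and $P\mapsto\D(P^{\op})^{\op}$ are again triangulated derivators. A stable $\infty$-category $\cc C$ gives the triangulated derivator $\D_{\cc C}:P\mapsto h\Fun(P,\cc C)$.

The next lemma is known in greater generality for derivators defined on all small categories \cite{SSV}.

\begin{lem}\label{tstr}
Let $\D(e)$ have a $t$-structure with heart $\cc A$, and let $Q=[p]$. The pointwise conditions define a $t$-structure on $\D(Q)$. The underlying diagram functor identifies its heart with $\cc A^Q$.
\end{lem}

\begin{proof}
For $X,Y\in\D([1])$ there is an exact sequence
\begin{multline*}
\Hom(\Sigma X_0,Y_1)\to\Hom(X,Y)\\ \to\Hom(X_0,Y_0)\oplus\Hom(X_1,Y_1)\to\Hom(X_0,Y_1).
\end{multline*}
It gives orthogonality, and shows that the underlying diagram functor is fully faithful on the heart. Essential surjectivity follows from (D3). Given $X$, use (D3) to lift the arrow $\tau_{\geq1}X_0\to\tau_{\geq1}X_1$ to an object $X'$, and the two counits to a map $X'\to X$. Its cone is pointwise in degrees $\leq0$. This settles $Q=[1]$.

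Iterating proves the assertions for the cubes $[1]^p$. They pass to retracts of posets, and $[p]$ is a retract of $[1]^p$.
\end{proof}

\section{The $S_\bullet$-construction}

For a finite nonempty totally ordered set $I$, let $\Ar I$ be the poset of pairs $i\leq j$. Call $X\in\D(P\times\Ar I)$ \emph{exact} if its values $X_{ii}\in\D(P)$ vanish and the squares with vertices $X_{ij},X_{ik},X_{jj},X_{jk}$ are cocartesian for $i\leq j\leq k$. This can be checked pointwise in $P$. The exact objects form a triangulated subcategory. By \cite[Proposition 3.1]{G} and its dual:
\begin{itemize}
\item[(D4)] Restriction to the top row $\{(0,j):j>0\}$ is an equivalence from the exact objects of $\D(P\times\Ar[p])$ to $\D(P\times[p-1])$. So is restriction to the last column $\{(i,p):i<p\}$.
\end{itemize}

\begin{defs}
A \emph{class on $P$} is a collection $\cc X$ of objects of $\D(P)$ which contains $0$ and is closed under isomorphism. Let $S_I\cc X$ be the class on $P\times\Ar I$ of exact objects with all $X_{ij}\in\cc X$, and put $S_p=S_{[p]}$. Let $i\cc X$ be the nerve of the groupoid of objects of $\cc X$ and their isomorphisms. Set
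$$\B\cc X=|iS_\bullet\cc X|,\qquad K(\D)=\Omega\B\D(e).$$
\end{defs}

The space $\B\cc X$ is connected, because $iS_0\cc X$ is contractible.

\begin{conv}
If $\D=\D_{\cc C}$ and $1\leq n\leq\infty$, we also allow $i\cc X$ to mean the $n$-truncation of the union of those components of $\Fun(P,\cc C)^\simeq$ that lie in $\cc X$. We then write $K^{(n)}(\cc C)=\Omega\B\D(e)$. Sections \ref{sadd} and \ref{sheart} apply to each of these meanings of $i$.
\end{conv}

Call a restriction functor $u^*:\cc X\to\cc Y$ between classes a \emph{strong equivalence} if it is essentially surjective and bijective on $\Hom(\Sigma^kX,X')$ for all $X,X'\in\cc X$ and $k\geq0$. It then induces an equivalence $i\cc X\to i\cc Y$ for every meaning of $i$. The equivalences in (D4) are strong.

We have $K^{(1)}(\cc C)=K(\D_{\cc C})$, and $K^{(\infty)}(\cc C)=K(\cc C)$ is Waldhausen's $K$-theory. In general $K^{(n)}(\cc C)$ is the $K$-theory of the $n$-derivator of $\cc C$. Raptis \cite{R} proved that the truncation map
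$$\mu_n:K(\cc C)\to K^{(n)}(\cc C)$$
is bijective on $\pi_j$ for $j\leq n$ and surjective on $\pi_{n+1}$.

If $\cc C$ is the bounded derived $\infty$-category of an exact category $\cc E$, then $\D^b(\cc E)\simeq\D_{\cc C}$ (see \cite[\S7.6]{Ci}). The map $\rho$ is the Gillet--Waldhausen equivalence $K(\cc E)\simeq K(\cc C)$ followed by $\mu_1$; see \cite[\S1]{MR}.

\section{The additivity theorem}\label{sadd}

We need additivity for classes that are not closed under cones, so we cannot simply quote \cite{CN,Co}. The homotopy below is McCarthy's \cite{Mc}, written as a restriction of diagrams.

\begin{prop}\label{add}
Let $U\subset P$ be a sieve with complement $V$, and let $\cc U$ and $\cc V$ be classes on $U$ and $V$. Put $\cc X=\{X:X|_U\in\cc U,\ X|_V\in\cc V\}$. Then $\B\cc X\to\B\cc U\times\B\cc V$ is an equivalence.
\end{prop}

\begin{proof}
Write $[r]*[s]=\{0<\dots<r<0'<\dots<s'\}$. Consider the subposets
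\begin{align*}
P_{r,s}&=(U\times\Ar[r])\cup(V\times\Ar([r]*[s])),\\
P'_{r,s}&=(U\times\Ar[r])\cup(V\times\Ar[s])
\end{align*}
of $P\times\Ar([r]*[s])$, where $[s]$ stands for the primed elements. Let $\cc Z_{r,s}$ be the class on $P_{r,s}$ of objects whose restrictions to the two pieces lie in $S_r\cc U$ and $S_{[r]*[s]}\cc V$. Define $\cc Z'_{r,s}$ on $P'_{r,s}$ in the same way, using $S_s\cc V$. Restriction gives a commutative diagram of bisimplicial spaces
$$\begin{CD}
iS_r\cc X@<<<i\cc Z_{r,s}@>>>i\cc Z'_{r,s}\\
@VVV@VVV@VVV\\
iS_r\cc U\times iS_r\cc V@<<<iS_r\cc U\times iS_{[r]*[s]}\cc V@>>>iS_r\cc U\times iS_s\cc V.
\end{CD}$$
It suffices to show that the horizontal maps and the right vertical map are equivalences after realization.

Fix $r$. The left horizontal maps are augmentations of simplicial objects in $s$. They have an extra degeneracy, induced by the maps $[r]*[s+1]\to[r]*[s]$ which fix $[r]$, send $0'$ to $r$ and send $(j+1)'$ to $j'$. So they realize to equivalences.

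Fix $s$. For a monotone map $\varphi:[r]\to[1]$, let $h_\varphi$ be the self-map of $[r]*[s]$ which sends $\varphi^{-1}(1)$ to $0'$ and fixes everything else. Let $H_\varphi:P_{r,s}\to P_{r,s}$ be the identity on the first piece and $\id\times\Ar(h_\varphi)$ on the second. It is monotone, since $h_\varphi\geq\id$ and $U$ is a sieve. The functors $H_\varphi^*$ preserve $\cc Z_{r,s}$ and form a simplicial homotopy in $r$. For $\varphi=0$ the map $H_\varphi$ is the identity, and for $\varphi=1$ it is a retraction onto $P'_{r,s}$. Hence $i\cc Z_{\bullet,s}\to i\cc Z'_{\bullet,s}$ is a simplicial homotopy equivalence. The case $U=\emptyset$ of this argument handles the lower right horizontal map.

Finally, let $a$ and $b$ be the inclusions of the first and second pieces of $P'_{r,s}$. For $Y\in S_s\cc V$, the value of $b_*Y$ at a point $(u,\alpha)$ of the first piece is the homotopy limit of $Y$ over $\{v\in V:v\geq u\}\times\Ar[s]$. This vanishes, because $\Ar[s]$ has a least element and $Y$ is zero there. Thus both $a_*$ and $b_*$ are extensions by zero on the objects in question. By (D1), $X\cong a_*a^*X\oplus b_*b^*X$ for every $X\in\cc Z'_{r,s}$. By adjunction, $\cc Z'_{r,s}\to S_r\cc U\times S_s\cc V$ is a strong equivalence.
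\end{proof}

\section{The theorem of the heart}\label{sheart}

Let $\D(e)$ have a bounded $t$-structure with heart $\cc A$ and homology functors $H_j$. Write $\D_{[a,b]}$ for the class of objects of $\D(e)$ with homology in degrees $a,\dots,b$.

\begin{prop}\label{step}
For $N\geq1$ the map $\B\D_{[1,N]}\to\B\D_{[0,N]}$ is an equivalence.
\end{prop}

\begin{proof}
Put $\cc N=\D_{[1,N]}$, and let $\cc F$ be either $\cc N$ or $\D_{[0,N]}$. We use Waldhausen's relative $S_\bullet$-construction \cite[\S1.5]{W3}. Let $\cc R_m$ be the class of exact objects $X$ on $\Ar\{-1<0<\dots<m\}$ such that
$$X_{-1,j}\in\cc F\quad(j\geq0),\qquad X_{ij}\in\Sigma\cc N\quad(0\leq i\leq j).$$
These are the strings $X_{-1,0}\to\dots\to X_{-1,m}$ in $\cc F$ all of whose maps have fibre in $\cc N$. Put $M_m(\cc F)=\B\cc R_m$ and $L_m=\B S_m(\Sigma\cc N)$. Restriction to $\Ar[m]$ is a simplicial map $M_\bullet(\cc F)\to L_\bullet$.

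\smallskip
I. \emph{There is a homotopy fibre sequence $\B\cc F\to|M_\bullet(\cc F)|\to|L_\bullet|$, compatible with the inclusion $\cc N\subset\D_{[0,N]}$.}

There are triangles $\Sigma^{-1}X_{jm}\to X_{-1,j}\to X_{-1,m}$, and $\cc F$ contains $\cc N$ and is closed under extensions. So in the definition of $\cc R_m$ the first condition need only be imposed for $j=m$. Restrict to the last column by (D4), and apply Proposition~\ref{add} to the sieve consisting of its least element $(-1,m)$. We find that
$$M_m(\cc F)\to\B\cc F\times L_m,\qquad X\mapsto(X_{-1,m},X|_{\Ar[m]})$$
is an equivalence. The degeneracy therefore identifies $M_0(\cc F)\simeq\B\cc F$ with the homotopy fibre of $M_m(\cc F)\to L_m$. Every $L_m$ is connected, so we may realize.

The base $|L_\bullet|$ is the same for both choices of $\cc F$. It thus remains to prove that $|M_\bullet(\cc F)|$ is contractible for both. This space is the realization of the bisimplicial space $iS_p\cc R_m$.

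\smallskip
II. \emph{Realization in the $m$-direction.} Fix $p\geq1$; the case $p=0$ is trivial. Let $Q$ be the top row of $\Ar[p]$, and give $\D(Q)$ the $t$-structure of Lemma~\ref{tstr}. By (D4), an object $Y\in\D(Q)$ extends to an exact object on $\Ar[p]$. Its values $Y^{kl}$ are exact functors of $Y$, and $Y^{kl}$ is a cone of $Y^{0k}\to Y^{0l}$. Put
$$\cc U=\{Y:\text{all }Y^{kl}\in\cc F\},\qquad\cc U'=\{Y:\text{all }Y^{kl}\in\cc N\}.$$
Let $\cc H$ be the intersection of $\cc U$ with the heart of $\D(Q)$. If $\cc F=\cc N$, then $\cc H=0$. If $\cc F=\D_{[0,N]}$, then $\cc H$ is the whole heart, because $N\geq1$ and a cone of a map in $\cc A$ lies in $\D_{[0,1]}$. In both cases
\begin{equation}\label{trunc}
Y\in\cc U\quad\Longrightarrow\quad H_0Y\in\cc H\ \text{ and }\ \tau_{\geq1}Y\in\cc U'.
\end{equation}
This is clear for $\cc F=\cc N$. In the other case, $(\tau_{\geq1}Y)^{kl}$ lies in degrees $\geq1$, being a cone of such objects. It lies in degrees $\leq N$ by the triangle $\Sigma^{-1}(H_0Y)^{kl}\to(\tau_{\geq1}Y)^{kl}\to Y^{kl}$.

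By (D4), restriction is a strong equivalence, simplicial in $m$, from $S_p\cc R_m$ to
$$\cc W_m=\{Y\in\D([m]\times Q):Y_j\in\cc U,\ \fib(Y_i\to Y_j)\in\cc U'\text{ for }i\leq j\}.$$
For $m\geq-1$ put $\cc W_m^+=\{Y\in\cc W_{m+1}:Y_{m+1}\in\cc H\}$. This is a simplicial object augmented to $\cc W^+_{-1}=\cc H$. Repeating the last term is an extra degeneracy, so $|i\cc W^+_\bullet|\simeq i\cc H$.

We claim that for $m\geq0$, restriction along $u:[m]\times Q\to[m+1]\times Q$ is a strong equivalence $\cc W_m^+\to\cc W_m$. Let $Y,Y'\in\cc W_m^+$, and let $v$ be the inclusion of $\{m+1\}\times Q$. The cone of $u_!u^*Y\to Y$ is $v_!Z$, where $Z=\cone(Y_m\to Y_{m+1})$ lies in degrees $\geq2$. Hence
$$\Hom(\Sigma^kv_!Z,Y')=\Hom(\Sigma^kZ,Y'_{m+1})=0\qquad(k\geq-1).$$
So $u^*$ is bijective on $\Hom(\Sigma^kY,Y')$ for $k\geq0$.

Now let $Y\in\cc W_m$. The map $Y_m\to H_0Y_m$ is adjoint to a map from $Y$ to the constant $[m]$-diagram at $H_0Y_m$. Lift it by (D3) to an object on $[m]\times[1]\times Q$. Restrict along the map $[m+1]\to[m]\times[1]$ given by $j\mapsto(j,0)$ for $j\leq m$ and $m+1\mapsto(m,1)$. This extends $Y$ by the term $H_0Y_m$. All the maps $Y_j\to Y_m$ are isomorphisms on $H_0$, so $\fib(Y_j\to H_0Y_m)\cong\tau_{\geq1}Y_j$. By \eqref{trunc} the extension lies in $\cc W_m^+$. This proves the claim, and we obtain equivalences
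\begin{equation}\label{zig}
|i\cc W_\bullet|\longleftarrow|i\cc W^+_\bullet|\longrightarrow i\cc H.
\end{equation}
For $\cc F=\cc N$ it follows that $|M_\bullet(\cc N)|$ is contractible.

\smallskip
III. \emph{The case $\cc F=\D_{[0,N]}$.} Let $T_p$ be the groupoid of functors $Z:\Ar[p]\to\cc A$ such that $Z_{kk}=0$ and
$$Z_{jk}\to Z_{jl}\to Z_{kl}\to0$$
is exact for $j\leq k\leq l$. Restriction to $Q$ identifies it with the groupoid of isomorphisms of $\cc A^Q$. Let $T_{m,p}$ be the groupoid of strings of $m$ composable isomorphisms in $T_p$. The degeneracy $T_p\to T_{m,p}$ is an equivalence.

Applying $H_0$ to the underlying diagram of $X_{-1,0}\to\dots\to X_{-1,m}$ defines a bisimplicial map $iS_p\cc R_m\to T_{m,p}$. For fixed $p$, the functor $H_0$ maps \eqref{zig} to the corresponding zigzag for strings of isomorphisms in $\cc A^Q$, which also consists of equivalences. On the right-hand terms it is the equivalence of Lemma~\ref{tstr}; here we use that $\Hom(\Sigma^kY,Y')=0$ for $k>0$ and $Y,Y'$ in the heart. Therefore $|M_\bullet(\cc F)|\simeq|T_\bullet|$.

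Fix a zero object of $\cc A$. Extend $Z\in T_p$ to $\Ar[p+1]$ by setting $Z_{k,p+1}=0$ for all $k$. The result lies in $T_{p+1}$, as only right exactness is required. This is an extra degeneracy for the augmentation $T_\bullet\to*$. So $|T_\bullet|$ is contractible.
\end{proof}

\begin{thm}\label{heart}
There are equivalences $|iS_\bullet\cc A|\leftarrow\B\D_{[0,0]}\to\B\D(e)$, where $S_\bullet\cc A$ is Waldhausen's construction for the exact category $\cc A$. In particular $K(\cc A)\simeq K(\D)$.
\end{thm}

\begin{proof}
The left map takes underlying diagrams. It is a levelwise equivalence, since by (D4) and Lemma~\ref{tstr} both sides are the groupoid of strings of monomorphisms in $\cc A$.

Shifting the $t$-structure in Proposition~\ref{step} gives $\B\D_{[a+1,b]}\simeq\B\D_{[a,b]}$ for $a<b$. Passing to the opposite derivator reverses the simplicial direction of $iS_\bullet$ and does not change its realization. Hence also $\B\D_{[a,b-1]}\simeq\B\D_{[a,b]}$. Thus $\B\D_{[0,0]}\to\B\D_{[-N,N]}$ is an equivalence for all $N$. By boundedness, $\B\D(e)$ is the increasing union of these spaces.
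\end{proof}

\begin{cor}\label{agree}
If a stable $\infty$-category $\cc C$ has a bounded t-structure, then $\mu_n:K(\cc C)\to K^{(n)}(\cc C)$ is an equivalence for every $n\geq1$.
\end{cor}

\begin{proof}
The equivalences of Theorem~\ref{heart} commute with truncation.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem~\ref{heart} and the case $n=1$ of Corollary~\ref{agree}. In \cite[Theorem 7.1]{G}, the subcategory $\cc E$ of an abelian category $\cc A$ is closed under extensions and kernels of epimorphisms, and every object of $\cc A$ has a finite $\cc E$-resolution. Then $D^b(\cc E)\to D^b(\cc A)$ is an equivalence \cite[\S12]{K1}, so $D^b(\cc E)$ has a bounded $t$-structure.
\end{proof}

\section{Counterexamples}

The map $\cc C^\simeq\to K^{(n)}(\cc C)$ factors through the $n$-truncation of $\cc C^\simeq$. To\"en and Vezzosi \cite{TV} used a truncation argument of this kind for the $K$-theory of spaces. We show that the truncation loses $K$-theory classes even for ordinary rings.

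\subsection{Dennis--Stein symbols}
Let $a,b$ be elements of a ring $R$ with $ab=ba=0$. Then $e_{12}(a)$ and $e_{21}(b)$ commute. The commutator of their lifts to the Steinberg group is, up to sign, the Dennis--Stein symbol $\langle a,b\rangle\in K_2(R)$; see \cite[III.5]{We}.

\begin{prop}\label{ds}
If $ab=ba=0$, then $\rho\langle a,b\rangle=0$ in $K_2(\D^b(\proj R))$.
\end{prop}

\begin{proof}
Let $G=\Z^2$ with generators $s,t$, and let $U=V=R^2$. Let $s,t$ act on $U$ by $e_{12}(1),1$, and on $V$ by $e_{12}(a),e_{21}(b)$. The map $d=\mathrm{diag}(a,1):U\to V$ is equivariant, so $G$ acts on the two-term complex $Y=\cone(d)$. Writing $E_{ij}$ for the matrix units, we have
$$E_{12}d=E_{12},\quad dE_{12}=aE_{12},\quad(bE_{21})d=0,\quad d(bE_{21})=bE_{21}.$$
Thus $s-1$ and $t-1$ are null-homotopic on $Y$, and $G$ acts trivially on $Y$ in $D^b(\proj R)$. So the map $[Y]:BG\to K(R)$ defined by the action becomes null-homotopic in $K(\D^b(\proj R))$.

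By Waldhausen's additivity theorem, $[Y]=[V]-[U]$. After translation to the base component, $[V]$ and $[U]$ lift to the simply connected space $BE(R)^+$. They therefore factor through the collapse $c:BG=S^1\times S^1\to S^2$. The resulting elements of $K_2(R)$ are, up to sign, the commutators of lifts of the two matrices, namely $\langle a,b\rangle$ and $0$. Hence $\rho\langle a,b\rangle\circ c$ is null-homotopic. Composition with $c$ is injective on homotopy classes of maps to a loop space, because $\Sigma c$ has a section.
\end{proof}

\begin{proof}[Proof of Theorem B(1)]
The group $K_2(\Z/4)$ has order two and is generated by $\langle2,2\rangle=\{-1,-1\}$ \cite{DS}, \cite[III.5]{We}. So $\rho$ is zero on $K_2$. It is also surjective on $K_2$, by Raptis's theorem.
\end{proof}

\subsection{Higher derivators and localization}
Let $n\geq1$, and let $X$ be an object of a stable $\infty$-category $\cc C$. An element $f\in\pi_n\End(X)=\pi_{n+1}(\cc C^\simeq,X)$ gives a class $[f]\in K_{n+1}(\cc C)$, natural for exact functors. By the factorization noted above,
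\begin{equation}\label{dies}
\mu_n[f]=0.
\end{equation}

Fix a field $k$. Let $E$ be a connective dg $k$-algebra with $\pi_0E=k$ and $\pi_jE=0$ for $0<j<n$. Waldhausen \cite[Proposition 1.2]{W2} identifies $\pi_{n+1}$ of the fibre of $K(E)\to K(k)$ with $HH_0(k;\pi_nE)=\pi_nE$, by means of the trace of matrices. Since $E\to\pi_0E=k$ is split, this gives
\begin{equation}\label{wald}
K_{n+1}(E)=K_{n+1}(k)\oplus\pi_nE,
\end{equation}
where the second summand is embedded by $f\mapsto[f]$.

Let $\Lambda_r$ be the path algebra over $k$ of the oriented cycle with $r$ vertices, modulo the paths of length two. It is self-injective, and $\Lambda_1=k[\varepsilon]/\varepsilon^2$. Its indecomposable modules are the simples $S_i$ and their projective covers $P_i$, for $i\in\Z/r$. The radical of $P_i$ is $S_{i+1}$.

\begin{thm}\label{sharp}
For every $n\geq1$, the map $\mu_n$ for $\cc C=\Perf\Lambda_{n+1}$ is not injective on $K_{n+1}$.
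\end{thm}

\begin{proof}
Consider the complex $X=(P_n\to\dots\to P_0)$ in degrees $n,\dots,0$, with nonzero differentials. Its homology is $S_0$ in degrees $0$ and $n$, and vanishes elsewhere. So $X$ is right orthogonal to the thick subcategory $\cc T$ generated by $P_1,\dots,P_n$. The cone of $P_0\to X$ lies in $\cc T$. Hence $E=\End(X)\simeq\operatorname{RHom}(P_0,X)$ has homotopy $k$ in degrees $0$ and $n$, and no other homotopy.

The composite $\Perf E\to\cc C\to\cc C/\cc T$ is fully faithful by orthogonality, and the image of $X$ generates the quotient. So $K_{n+1}(E)\to K_{n+1}(\cc C)$ is injective. Now apply \eqref{wald} and \eqref{dies} to a nonzero $f\in\pi_nE$.
\end{proof}

The stable module category $\stmod\Lambda_n$ is the Verdier quotient of $D^b(\fmod\Lambda_n)$ by $\Perf\Lambda_n$. For $n=1$ the resulting exact sequence of derivators is one of those considered in \cite{MR}. The case $n=1$ of the next theorem is Theorem B(2).

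\begin{thm}\label{loc}
For every $n\geq1$, the functor $K^{(n)}$ does not take
$$\cc C'=\Perf\Lambda_n\longrightarrow\cc C=D^b(\fmod\Lambda_n)\longrightarrow\cc C''=\stmod\Lambda_n$$
to a homotopy fibre sequence.
\end{thm}

\begin{proof}
Suppose it does. Then $\mu_n$ maps the exact sequence
$$K_{n+1}(\cc C')\to K_{n+1}(\cc C)\to K_{n+1}(\cc C'')\to K_n(\cc C')$$
to an exact sequence. It is surjective on the first term and bijective on the last by Raptis's theorem. It is bijective on the second by Corollary~\ref{agree}. By the four lemma it is injective on $K_{n+1}(\cc C'')$. In view of \eqref{dies}, it suffices to find a nonzero class of the form $[t]$ in this group.

In $\cc C''$ we have $\Sigma^{-1}S_i\cong S_{i+1}$. So $S_0$ generates $\cc C''$, and $\pi_*\End(S_0)=k[t^{\pm1}]$ with $|t|=n$. Let $E=k[t]$ be the free dg algebra on a cycle of degree $n$. The map $E\to\End(S_0)$ is the localization at $t$. It identifies $\cc C''$, up to direct summands, with the quotient of $\Perf E$ by the thick subcategory $\cc T$ generated by $\cone(t)$.

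The category $\cc T$ consists of the $E$-modules with finite-dimensional total homotopy. It has a bounded $t$-structure with heart $\fmod k$. By Theorem~\ref{heart}, the functor $-\otimes_k\cone(t)$ induces an equivalence $K(k)\simeq K(\cc T)$. By additivity, the composite $K(k)\to K(\cc T)\to K(E)$ is $1-(-1)^n$ times the map induced by the unit $k\to E$. The localization sequence now shows that the kernel of $K_{n+1}(E)\to K_{n+1}(\cc C'')$ lies in the first summand of \eqref{wald}. Hence $[t]\neq0$ in $K_{n+1}(\cc C'')$.
\end{proof}

\begin{rem}
For $k=\mathbb F_2$ and $n=1$ there is no long exact sequence at all. The ordinary localization sequence gives $K_2(\cc C'')=\Z/2$, and this group is generated by $[t]$. Hence $K_2^{(1)}(\cc C'')=0$, whereas $K_1^{(1)}(\cc C')=\Z/2$ and $K_1^{(1)}(\cc C)=0$.
\end{rem}

\section{Singular rings}

Theorem C is the case $n=1$ of the following result.

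\begin{thm}\label{reg}
Let $R$ be a commutative noetherian $\Q$-algebra and $1\leq n<\infty$. Then $\mu_n:K(R)\to K^{(n)}(\Perf R)$ is an equivalence if and only if $R$ is regular.
\end{thm}

The proof needs three lemmas. Fix $n$. Hochschild homology $HH$ and cyclic homology $HC$ are regarded as complexes and are taken over $\Q$, unless another field is indicated. Tensor products are derived.

For a commutative $\Q$-algebra $S$, let $\cc C_S$ be the dg category of bounded complexes in $\proj S$, with morphism complexes $\hom$. Let $\cc P_S$ be the dg category with the same objects and morphism complexes $\tau_{\geq0}\hom$. Truncations of $\cc P_S$-bimodules are again $\cc P_S$-bimodules. So there is a map
$$\theta_S:HH(\cc P_S;\tau_{\geq n}\hom)\longrightarrow HH(\cc C_S)\simeq HH(S).$$
It is natural in $S$, and is $S$-linear for the action on the coefficients.

\begin{lem}\label{null}
If $\mu_n$ is an equivalence for $\Perf R$, then $\theta_R=0$ in $D(R)$.
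\end{lem}

\begin{proof}
Waldhausen's construction $S_\bullet\cc C_R$ is a simplicial $R$-linear dg category. Let $\cc P_p$ and $\cc Q_p$ be obtained from $S_p\cc C_R$ by truncating the morphism complexes to degrees $\geq0$ and $[0,n-1]$ respectively. Thus $\cc P_1=\cc P_R$. Both are additive $\infty$-categories, and $\cc Q_p^\simeq$ is the $n$-truncation of $\cc P_p^\simeq$. By hypothesis, $|\cc P_\bullet^\simeq|\to|\cc Q_\bullet^\simeq|$ is an equivalence.

Let $K^\oplus$ denote the connective spectrum obtained by group completion with respect to direct sum. Group completion commutes with realization, and the two realizations above are connected, hence already group complete. So $|K^\oplus(\cc P_\bullet)|\to|K^\oplus(\cc Q_\bullet)|$ is an equivalence.

We now use Goodwillie's theorem \cite{Go}. For a map of connective dg $\Q$-algebras which is bijective on $\pi_0$, the Chern character and the norm map give equivalences of relative terms
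$$K_{\mathrm{rel}}\otimes\Q\longrightarrow HC^-_{\mathrm{rel}}\longleftarrow\Sigma HC_{\mathrm{rel}}.$$
These maps are natural for dg functors between categories of projective modules. The category $\cc P_p$ is the filtered union of its subcategories $\add X\simeq\proj(\tau_{\geq0}\End X)$. The corresponding subcategories of $\cc Q_p$ are $\proj(\tau_{[0,n-1]}\End X)$. Both $K^\oplus$ and $HC$ commute with filtered colimits. Taking the colimit over the poset of these subcategories gives an equivalence, natural in $[p]$,
$$\fib\bigl(K^\oplus(\cc P_p)\to K^\oplus(\cc Q_p)\bigr)\otimes\Q\simeq\Sigma\fib\bigl(HC(\cc P_p)\to HC(\cc Q_p)\bigr).$$

Let $Z$ be the fibre of $|HH(\cc P_\bullet)|\to|HH(\cc Q_\bullet)|$. We have shown that $Z_{hS^1}=0$. But $Z$ is bounded below, and its lowest nonzero homotopy group would also be that of $Z_{hS^1}$. So $Z=0$.

The inclusions of $1$-simplices give a commutative diagram in $D(R)$
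$$\begin{CD}
HH(\cc Q_1)@<<<HH(\cc P_1)@>>>HH(\cc C_R)\\
@VVV@VVV@VV{\simeq}V\\
\Sigma^{-1}|HH(\cc Q_\bullet)|@<{\simeq}<<\Sigma^{-1}|HH(\cc P_\bullet)|@>>>\Sigma^{-1}|HH(S_\bullet\cc C_R)|.
\end{CD}$$
The right vertical map is an equivalence, because additivity of Hochschild homology \cite{K2} identifies $HH(S_\bullet\cc C_R)$ with the bar construction of $HH(\cc C_R)$. Hence $HH(\cc P_1)\to HH(\cc C_R)$ factors through $HH(\cc Q_1)$. Finally, the map $HH(\cc P_1;\tau_{\geq n}\hom)\to HH(\cc Q_1)$ is zero, as it is zero on the coefficients.
\end{proof}

The next proof is a variant of the standard ghost lemma.

\begin{lem}\label{ghost}
Let $S$ be a finitely generated commutative $\Q$-algebra with an augmentation $S\to\Q$. Let $\mathbf K$ be the Koszul complex on generators $z_1,\dots,z_r$ of the augmentation ideal. Then $\theta_S\otimes_S\mathbf K$ is surjective on $\pi_d$ for all large $d$.
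\end{lem}

\begin{proof}
Write $\cc P=\cc P_S$. For $L\in D(S)$ let $\widetilde L$ be the $\cc P$-bimodule $\hom\otimes_SL$, and put $H^{<q}(L)=HH(\cc P;\tau_{<q}\widetilde L)$. Say that $L$ has \emph{level $c$} if
$$\pi_dH^{<q+c}(L)\to\pi_dH^{<q}(L)$$
is zero whenever $q\in\Z$ and $d\geq q+c$. This property is invariant under shifts of $L$.

\smallskip
I. \emph{The module $\Q$ has level $2$.} We have
$$\widetilde\Q(X,Y)=\hom(X,\Q)\otimes_\Q(Y\otimes_S\Q).$$
So each $\pi_j\widetilde\Q$ is a sum of bimodules $G\otimes_\Q F$, where $G=\pi_b\hom(-,\Q)$ and $F$ is a module concentrated in degree zero. For these, $HH(\cc P;G\otimes_\Q F)=G\otimes_{\cc P}F$.

The module $G$ is a filtered colimit of modules $\pi_0\hom(-,X)$ with $X$ perfect. There is a cofibre sequence
$$\Sigma\,\cc P(-,\Sigma^{-1}X)\to\cc P(-,X)\to\pi_0\hom(-,X).$$
Hence $\pi_0\hom(-,X)\otimes_{\cc P}F$ is the cone of a map $\Sigma F(\Sigma^{-1}X)\to F(X)$. It follows that $HH(\cc P;\pi_j\widetilde\Q)$ lies in degrees $\leq2$. Since $\tau_{<q}\widetilde\Q$ is the colimit of its truncations $\tau_{[-m,q-1]}\widetilde\Q$, we get $\pi_dH^{<q}(\Q)=0$ for $d\geq q+2$.

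\smallskip
II. \emph{If $L'\to L\to L''$ is a triangle and $L',L''$ have levels $c',c''$, then $L$ has level $c=c'+c''+1$.} Put $m=q+c'+1$, and let $F$ be the fibre of $\tau_{<m}\widetilde L\to\tau_{<m}\widetilde{L''}$. The fibre of $\widetilde{L'}\to F$ lies in degrees $\geq m-1$, so $\tau_{<m-1}\widetilde{L'}\simeq\tau_{<m-1}F$.

Let $d\geq q+c$ and $x\in\pi_dH^{<q+c}(L)$. Then $x$ vanishes in $H^{<m}(L'')$, so its image in $H^{<m}(L)$ lifts to $HH(\cc P;F)$. Its image in $H^{<m-1}(L)$ therefore lifts to $H^{<m-1}(L')=H^{<q+c'}(L')$. This lift vanishes in $H^{<q}(L')$, and so $x$ vanishes in $H^{<q}(L)$.

\smallskip
III. The complex $\mathbf K$ is a finite iterated extension of shifts of $\Q$, so it has some level $c$. Put $q=n+r$, and let $d\geq q+c$. Inclusion of the object $S$ gives a map $HH(S;\mathbf K)\to HH(\cc P;\widetilde{\mathbf K})$. Its composite with the map to $HH(\cc C_S)\otimes_S\mathbf K$ is the Morita equivalence.

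Every class in $\pi_dHH(\cc P;\widetilde{\mathbf K})$ vanishes in $H^{<q}(\mathbf K)$, and so lifts to $HH(\cc P;\tau_{\geq q}\widetilde{\mathbf K})$. The bimodule $(\tau_{<n}\hom)\otimes_S\mathbf K$ lies in degrees $<q$. Hence $\tau_{\geq q}\widetilde{\mathbf K}\to\widetilde{\mathbf K}$ factors through $(\tau_{\geq n}\hom)\otimes_S\mathbf K$. This proves surjectivity.
\end{proof}

The classes in the last lemma are analogous to those used by Avramov and Vigu\'e-Poirrier \cite{AV} in their Hochschild criterion for smoothness.

\begin{lem}\label{detect}
Let $R$ be a commutative noetherian $\Q$-algebra which is not regular. There are $S$ and $\mathbf K$ as in Lemma~\ref{ghost}, and a homomorphism $S\to R$, such that
$$HH(S)\otimes_S\mathbf K\to HH(R)\otimes_S\mathbf K$$
is nonzero on $\pi_{2j}$ for every $j\geq0$.
\end{lem}

\begin{proof}
Choose a maximal ideal $\mathfrak m$ with $R_{\mathfrak m}$ singular. Choose $x_1,\dots,x_s\in\mathfrak m$ which minimally generate $\mathfrak mR_{\mathfrak m}$. They do not form a regular sequence in $R_{\mathfrak m}$. So there is a relation $\sum a_ix_i=0$ giving a nonzero class in the first Koszul homology of $R_{\mathfrak m}$. By minimality, and after clearing denominators, we may assume that $a_i\in\mathfrak m$ and that the relation holds in $R$. Put
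$$S=\Q[X_1,\dots,X_s,A_1,\dots,A_s]\big/\bigl(\textstyle\sum A_iX_i\bigr).$$
Map $S$ to $R$ by $X_i\mapsto x_i$ and $A_i\mapsto a_i$. Let $\mathbf K=S\langle\xi_i,\alpha_i\rangle$ be the Koszul complex, with $\partial\xi_i=X_i$ and $\partial\alpha_i=A_i$.

Let $\widehat R$ be the $\mathfrak m$-adic completion, with a coefficient field $\kappa$. There is a commutative diagram
$$\begin{CD}
HH_*(S;\mathbf K)@>>>HH_*(S;\Q)@=\Tor^S_*(\Q,\Q)\\
@VVV@VVV@VVV\\
HH_*(R;R\otimes_S\mathbf K)@>>>HH_*(\widehat R/\kappa;\kappa)@=\Tor^{\widehat R}_*(\kappa,\kappa).
\end{CD}$$
We show that the upper left arrow is surjective, and that the right vertical arrow is nonzero in every even degree.

Resolve $S$ by the dg algebra $\Q[X,A,Y]$ with $|Y|=1$ and $\partial Y=\sum A_iX_i$. Hochschild homology is computed by the differential forms on this resolution \cite{BV}. So $HH(S;\mathbf K)$ is the graded commutative dg algebra $\mathbf K[\delta X,\delta A,\delta Y]$. Here $\delta X_i$ and $\delta A_i$ are cycles of degree $1$, the element $\delta Y$ has degree $2$, and
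$$\partial(\delta Y)=-\sum(X_i\,\delta A_i+A_i\,\delta X_i).$$
Likewise $HH(S;\Q)=\Q[\delta X,\delta A,\delta Y]$, with zero differential. The cycles $\delta X_i$, $\delta A_i$ and $\delta Y+\sum(\xi_i\,\delta A_i+\alpha_i\,\delta X_i)$ map to its generators. This proves surjectivity.

Tate's resolution of $\Q$ over $S$ is $S\langle\xi_i,\alpha_i,T\rangle$, with $|T|=2$ and $\partial T=\sum A_i\xi_i$. The acyclic closure of $\kappa$ over $\widehat R$ has the form $\widehat R\langle\xi_i,T_1,\dots\rangle$. Its variables of degree $2$ kill a basis of the first Koszul homology, so we may take $\partial T_1=\sum a_i\xi_i$. This resolution is minimal by the theorem of Gulliksen and Schoeller \cite[\S6.3]{Av}. In particular $T_1^j\neq0$ in $\Tor^{\widehat R}_{2j}(\kappa,\kappa)$.

Write $a_i=\sum_lc_{il}x_l$ in $\widehat R$. The assignments $\xi_i\mapsto\xi_i$, $\alpha_i\mapsto\sum_lc_{il}\xi_l$ and $T\mapsto T_1$ define a map of resolutions. It sends the class of $T^j$ to that of $T_1^j$.
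\end{proof}

\begin{proof}[Proof of Theorem~\ref{reg}]
If $R$ is regular, then $\Perf R=D^b(\fmod R)$, and Corollary~\ref{agree} applies.

Suppose that $R$ is not regular and that $\mu_n$ is an equivalence. Take $S\to R$ and $\mathbf K$ from Lemma~\ref{detect}. By Lemma~\ref{ghost}, every class of large degree in $HH(S)\otimes_S\mathbf K$ is in the image of $\theta_S\otimes_S\mathbf K$. By naturality, its image in $HH(R)\otimes_S\mathbf K$ is in the image of $\theta_R\otimes_S\mathbf K$. The latter map is zero by Lemma~\ref{null}. This contradicts Lemma~\ref{detect}.
\end{proof}

\section{Concluding remarks}

The degree in Theorem B(1) is the lowest possible, by \cite{M,Mu}. Likewise, Theorem~\ref{sharp} shows that $K_n$ is the last group on which $\mu_n$ is always bijective. Theorem~\ref{loc} shows that passing to a higher finite $n$ does not restore localization.

Theorem A gives the ``if'' part of Theorem C for regular noetherian rings of any characteristic. We have not proved the converse for rings that do not contain $\Q$. The obstacle is Lemma~\ref{null}, which relies on Goodwillie's theorem. For such rings Proposition~\ref{ds} gives a partial answer: $\rho$ is not an equivalence whenever some symbol $\langle a,b\rangle$ with $ab=ba=0$ is nonzero.

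\begin{question}
Is every commutative noetherian ring $R$ for which $K(R)\to K(\D^b(\proj R))$ is an equivalence regular?
\end{question}

\end{document}
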